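# The Sullivan conjecture for cellular motivic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Lannes' theory of maps out of $B\mathbb Z/p$ to motivic spaces over a field $k$ of characteristic zero, and use it to prove the Sullivan conjecture for spaces built from Tate cells. In particular, if $\mathrm{cd}_2(k)<\infty$, the space of pointed maps from $B\mu_p$ to a nilpotent finite cellular motivic space is contractible. In contrast with topology, this stays true after stabilizing with respect to $S^1$. We also prove the fixed point form of the conjecture, for example for flag varieties, and we compute the space of maps from $B\mu_p$ to the Bousfield–Kan completion of $B\mathrm{GL}_n$. The proofs build on the monadic resolutions of Bachmann, Engelmann and Mattis.

**Contents**

1. Introduction
2. Setup for the rest of the article
3. Eilenberg–Mac Lane spaces
4. Bousfield–Kan completion
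5. Applications

Appendix A. The resolution by $S^1$-stabilization

## 1. Introduction

Mapping spaces are rarely computable when the source is infinite dimensional. Following Bousfield and Kan [BK72], one can resolve the target by Eilenberg–Mac Lane spaces and so turn the problem into algebra. The question is then *whether this algebra can be solved*. For the source $B\mathbb Z/p$ it can, and the outcome is the best known application of the Bousfield–Kan completion $X\mapsto\hat X$ at $\mathbb F_p$.

**Theorem** (Miller [Mil84]; Carlsson [Car91], Dwyer–Miller–Neisendorfer [DMN89], Lannes [Lan92]). *Let $X$ be a finite complex.*

- *The map $X\to \mathrm{Map}(B\mathbb Z/p,X)$ is an equivalence.*
- *If $\mathbb Z/p$ acts cellularly on $X$, then $\widehat{X^{\mathbb Z/p}}\to(\hat X)^{h\mathbb Z/p}$ is an equivalence.*

Bachmann, Engelmann and Mattis [BEM] recently proved convergence theorems for the analogous resolutions of motivic spaces. In this article we solve the corresponding algebra and obtain motivic versions of both statements.

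### 1.1. Digression: what replaces finite dimensionality?

Fix a field $k$ of characteristic zero and a prime $p$. Let $B=B\mu_p$ be the étale classifying space of $\mu_p$. Call a motivic space or $S^1$-spectrum $Y$ *null* if the map $Y\to Y^B=\underline{\mathrm{Map}}(B,Y)$ is an equivalence.

Simplicial dimension is irrelevant here. Every constant sheaf is null, including the one on $B\mathbb Z/p$, whereas $B$ is $1$-truncated and not null. What has to be bounded is the *weight*.

**Remark 1.1.** Betti realization does not reduce the problem to topology. We will see that $\Sigma^\infty_{S^1}S^{2n,n}$ is null, although its realization $\Sigma^\infty S^{2n}$ is far from null by the Segal conjecture. Motivically, this failure only appears once $\mathbb G_m$ is inverted; see the motivic Segal conjecture of Gregersen and Rognes [GR23].

### 1.2. Results

#### 1.2.1. Trivial actions

An $S^1$-spectrum is *finite cellular* if it lies in the thick subcategory generated by the $S^{2n,n}$ with $n\ge0$. A pointed motivic space is finite cellular if its $S^1$-suspension spectrum is.

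**Theorem 1** (Theorems 5.6 and 5.7, Corollary 5.8). *Assume that $\mathrm{cd}_2(k)<\infty$.*

1. *Every finite cellular $S^1$-spectrum is null.*
2. *Every nilpotent finite cellular motivic space $X$ is null. In particular, $\underline{\mathrm{Map}}_*(B\mu_p,X)\simeq *$.*
3. *If $X$ is any pointed smooth variety, then every pointed map of motivic spaces $B\mu_p\to X$ becomes zero in $\mathcal{SH}(k)$.*

No completion appears in these statements. By homotopy purity, a smooth variety stratified by pieces $\mathbb A^a\times\mathbb G_m^b$ is finite cellular. Thus (2) applies to $\mathrm{SL}_n$, to $\mathrm{Sp}_{2n}$ and to the Stiefel varieties $\mathrm{GL}_n/\mathrm{GL}_r$ with $r\ge2$. It also applies to all simply connected motivic spheres.

#### 1.2.2. Fixed points

Write $\hat X$ for the Bousfield–Kan completion of $X$ at mod $p$ motivic cohomology.

**Theorem 2** (Theorem 5.1, Example 5.2). *Let $X$ be a smooth projective variety with a $\mathbb G_m$-action whose fixed locus consists of finitely many rational points. Then*
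$$\widehat{X^{\mu_p}}\simeq(\hat X)^{h\mu_p}.$$

This covers split flag varieties and smooth projective toric varieties. Theorem 5.1 only needs a hypothesis on the motives of $X$ and $X^{\mu_p}$.

#### 1.2.3. Classifying spaces

The next result is the analog of a theorem of Dwyer and Zabrodsky [DZ87].

**Theorem 3** (Theorem 5.3). *Let $\rho$ run through the conjugacy classes of homomorphisms $\mu_p\to\mathrm{GL}_n$, and let $Z(\rho)$ be the centralizer. Then*
$$\underline{\mathrm{Map}}(B\mu_p,\widehat{B\mathrm{GL}_n})\simeq\coprod_\rho\widehat{BZ(\rho)}.$$

**Remark 1.2.** We do not know whether Theorem 1(2) holds without cellularity. For general smooth varieties we only prove the weaker statement (3).

### 1.3. Ingredients of the proof

Let $\bar H(Y)$ be the mod $p$ motivic cohomology of $Y$ modulo the classes of positive weight coming from $k$. For the spaces we consider, the reduced powers act unstably on $\bar H(Y)$ *with respect to the weight*. Hence we can apply Lannes' functor $T$.

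The core of the article is Theorem 3.1, which says that $T\bar H(K)\simeq\bar H(K^B)$ when $K$ represents $H^{m,n}$ with $m\ge2n$. To prove it we determine the weight of every operation in the Milnor basis. Resolving by such spaces then gives a version of Lannes' comparison theorem. Here *admissible* refers to a splitting condition on the motive (Definition 2.1).

**Theorem 4** (Theorem 4.3). *Let $X$ and $Z$ be admissible, and let $B\times Z\to X$ induce an isomorphism $T\bar H(X)\to\bar H(Z)$. Then $\hat Z\simeq(\hat X)^B$.*

Spaces such as $\mathrm{SL}_n$ are not admissible. We reach them by a second resolution, along $S^1$-stabilization, which converges by the principal fibration lemma of [BEM]. Their convergence theorem for $H\mathbb F_p$ is what allows us to remove the completion in Theorem 1.

The overall strategy is that of [Lan92]. Our handling of resolutions is inspired by Bousfield [Bou03] and Morel [Mor96]. Combining a resolution by stabilization with the Snaith splitting is an idea of Carlsson [Car91]. The input on motivic Eilenberg–Mac Lane spaces is due to Voevodsky [Voe10], and the two kinds of power operations in Lemma 3.2 are compared in [BJ15]. For a recent new proof of the topological theorem, see [BS26]. We know of no earlier form of the conjecture for motivic spaces.

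### 1.4. Organization

Section 2 introduces $\bar H$ and recalls the properties of $T$. Section 3 treats Eilenberg–Mac Lane spaces. Section 4 proves the comparison theorem, in a form relative to $B$. Section 5 deduces Theorems 1–3. Appendix A collects what we need about $S^1$-stabilization.

### 1.5. Notation and conventions

We work with $\infty$-categories throughout. Motives and cohomology have coefficients in $\mathbb F_p$.

| notation | meaning | reference |
|---|---|---|
| $M\dashv\Omega^\infty$ | adjunction between $\mathcal S\mathrm{pc}(k)$ and $\mathrm{DM}(k,\mathbb F_p)$ | |
| $K(w,d)$ | $\Omega^\infty\mathbb F_p(w)[d]$ | |
| $\mathrm{CB}^\bullet Y$, $\hat Y$ | $(\Omega^\infty M)^{\bullet+1}Y$ and its totalization | §4 |
| $\mathbb M$, $\bar H$ | $H^{*,*}(k)$ and cohomology modulo $\mathbb M^+$ | §2.1 |
| $T$, $T_1$, $\lambda_e$ | Lannes' functor, a summand, the comparison map | §2.2 |
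| $\pi_\sharp\dashv\pi^*\dashv\Gamma$ | functors for $\pi\colon B\to\mathrm{Spec}\,k$ | §2.3 |
| $Q$ | $\Omega^\infty_{S^1}\Sigma^\infty_{S^1}$ on pointed motivic spaces | Appendix A |

## 2. Setup for the rest of the article

### 2.1. Split motives

The group $\mathbb M^{d,w}$ vanishes unless $0\le d\le w$, and $\mathbb M^{0,0}=\mathbb F_p$. Let $\mathbb M^+$ be the ideal of elements of positive weight.

**Definition 2.1.** A motive is *split* if it is a sum of objects $\mathbb F_p(w)[d]$ with $0\le w\le d$, finitely many for each $d$. It is *admissible* if moreover $d\ge2w$ for all summands. A space is split or admissible if its motive is.

The cohomology of a split space is free over $\mathbb M$ and satisfies the Künneth formula.

**Example 2.2.**

1. The space $B$ is split. Its cohomology has the basis $v^i,uv^i$ ($i\ge0$), where $u\in H^{1,1}$ and $v\in H^{2,1}$ [Voe03, §6].
2. If $d\ge2w$, then $K(w,d)$ is admissible. For $k=\mathbb C$, its Betti realization has the mod $p$ cohomology of $K(\mathbb F_p,d)$ [Voe10, §§3.2–3.3].
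3. Let $N$ be an admissible motive. Its summands become arbitrarily connective, so their sum is also their product. Thus $\Omega^\infty N$ is a product of spaces as in (2), and it is also the filtered colimit of the finite subproducts. Hence $\Omega^\infty N$ is admissible, and each of its cohomology groups agrees with that of all large finite subproducts.

Put $\bar H(Y)=H^{*,*}(Y)/\mathbb M^+H^{*,*}(Y)$. The reduced powers $P^i$ (meaning $\mathrm{Sq}^{2i}$ if $p=2$) act on $\bar H(Y)$ and raise the weight by $i(p-1)$. They satisfy the classical Cartan formula and Adem relations for reduced powers, because the motivic correction terms have coefficients in $\mathbb M^+$. For example, $\bar H(B)=\mathbb F_p[v]\otimes\Lambda(u)$, with $P^iu=0$ for $i>0$. For split spaces, $\bar H$ is unchanged by extension of $k$.

**Lemma 2.3.** *Let $C$ be a complex of flat $\mathbb M$-modules concentrated in nonnegative weights. If $C/\mathbb M^+C$ is exact, then so is $C$.*

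*Proof.* Filter $C$ by the ideals of elements of $\mathbb M$ of weight $\ge j$. The filtration is finite in each weight, and its layers are $\mathbb M^{*,j}\otimes_{\mathbb F_p}C/\mathbb M^+C$. ∎

### 2.2. Lannes' functor

Call a weight-graded module over the reduced powers *unstable* if $P^ix=0$ whenever $i$ exceeds the weight of $x$. After doubling the grading, these are the classical unstable modules concentrated in even degrees. Lannes' functor preserves this category, and on it $T$ is left adjoint to $\mathbb F_p[v]\otimes(-)$. We use the following properties [Lan92, §§2–3], [Sch94, Chapters 3 and 6].

- **(T1)** $T$ is exact and commutes with colimits and tensor products.
- **(T2)** If $N$ is a union of finite submodules, then the map $TN\to N$ adjoint to $x\mapsto1\otimes x$ is an isomorphism.
- **(T3)** $T\mathbb F_p[v]\simeq\prod_{a\in\mathbb F_p}\mathbb F_p[v]$, where the $a$-th projection is adjoint to $v\mapsto av\otimes1+1\otimes v$.

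If $N$ is an unstable $\mathbb F_p[v]$-module, then $TN$ is a module over the product in (T3). We write $T_1N$ for the summand indexed by $a=1$. The functor $T_1$ is exact. It kills finite modules, since for these (T2) shows that only the summand $a=0$ is nonzero.

Let $X$ and $Z$ be split spaces with unstable $\bar H$, and let $e\colon B\times Z\to X$ be a map. Setting $u=0$ in $e^*$ gives a map $\bar H(X)\to\mathbb F_p[v]\otimes\bar H(Z)$. Its adjoint is an algebra map
$$\lambda_e\colon T\bar H(X)\to\bar H(Z).$$
The image of $\lambda_e$ contains the coefficient of $v^j$ in $e^*x$, for all $x$ and $j$.

### 2.3. Spaces over $B$

The space $B=K(1,1)$ is a commutative group. It is the quotient of $\mathbb G_m$ by the action of $\mathbb G_m$ through the $p$-th power, so it is the realization of a simplicial scheme $B_\bullet$ with $B_s=\mathbb G_m^{s+1}$.

Put $\mathcal S\mathrm{pc}(B)=\lim\mathcal S\mathrm{pc}(B_\bullet)$, and define $\mathrm{DM}(B)$ in the same way. The face maps of $B_\bullet$ are smooth. Hence the adjunction $M\dashv\Omega^\infty$ extends to $B$ and commutes with the pullback $\pi^*$ from $k$. The functor $\pi^*$ has a left adjoint $\pi_\sharp$ and a right adjoint $\Gamma$, with $\pi_\sharp\pi^*X=B\times X$ and $\Gamma\pi^*X=X^B$.

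A smooth $\mu_p$-variety defines an object of $\mathcal S\mathrm{pc}(B)$. In this case $\pi_\sharp$ is the Borel construction, and $\Gamma$ is what we mean by $(-)^{h\mu_p}$.

We call $Y\in\mathcal S\mathrm{pc}(B)$ *admissible* if its motive is $\pi^*N$ for an admissible $N$. The cohomology of $Y$ means that of $\pi_\sharp Y$, and it is then free over $H^{*,*}(B)$.

Suppose that $\bar H(Y)$ and $\bar H(Z)$ are unstable, and let $e\colon\pi^*Z\to Y$ be a map. Apply the construction of §2.2 to
$$B\times(B\times Z)\xrightarrow{\ \mathrm{mult}\ }B\times Z\xrightarrow{\ \pi_\sharp e\ }\pi_\sharp Y.$$
By (T3), the result factors through a map
$$\lambda'_e\colon T_1\bar H(Y)\to\bar H(B)\otimes\bar H(Z).$$

**Lemma 2.4.** *Let $Y=\pi^*X$, so that $e$ corresponds to a map $B\times Z\to X$. Then $\lambda'_e$ is an isomorphism if and only if $\lambda_e$ is.*

*Proof.* By (T1)–(T3) we have $T_1\bar H(Y)=\bar H(B)\otimes T\bar H(X)$. So $\lambda'_e$ is a map of free $\bar H(B)$-modules in nonnegative weights. Its reduction modulo $(u,v)$ is $\lambda_e$. ∎

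## 3. Eilenberg–Mac Lane spaces

Let $\mathcal E_k$ be the full subcategory of $\mathcal S\mathrm{pc}(k)$ on the finite products of spaces $K(n,m)$ with $m\ge2n\ge0$. By Example 2.2(1),
$$K(n,m)^B\simeq\prod_{i=0}^nK(n-i,m-2i)\times\prod_{i=1}^nK(n-i,m-2i+1).\tag{3.1}$$
The evaluation map pulls the fundamental class $\iota$ back to $\sum v^i\iota_i+\sum uv^{i-1}\iota'_i$, where $\iota_i$ and $\iota'_i$ are the fundamental classes of the factors. In particular, $(-)^B$ preserves $\mathcal E_k$.

**Theorem 3.1.** *Let $K\in\mathcal E_k$. Then $\bar H(K)$ is unstable, and $\lambda_{\mathrm{ev}}\colon T\bar H(K)\to\bar H(K^B)$ is an isomorphism.*

By (T1) we may assume that $K=K(n,m)$. The case $n=0$ follows from (T2), so let $n\ge1$. Everything is split and defined over $\mathbb Q$, so we may also assume that $k=\mathbb C$. We keep these assumptions for the rest of the section.

### 3.1. The weight filtration

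For a split space $Y$, write $H^*(Y)$ for the cohomology of its Betti realization, and let $W_w$ be the image of $H^{*,w}(Y)$ in it. Since $\mathbb M$ is polynomial on a class of bidegree $(0,1)$, this is an increasing exhaustive filtration with
$$\bar H(Y)=\mathrm{gr}^W H^*(Y).$$
This identification is compatible with products and reduced powers.

**Lemma 3.2.** *If $x\in W_w$, then $\beta x\in W_w$ and $P^ix\in W_{w+(p-1)\min(i,w)}$.*

*Proof.* The motivic operations show that $\beta x\in W_w$ and $P^ix\in W_{w+(p-1)i}$. It remains to see that $P^ix\in W_{pw}$.

Represent $x$ by a map $M(Y)\to\mathbb F_p(w)[d]$ and take its $p$-th tensor power. The automorphism space of $\mathbb F_p(pw)[pd]$ is the discrete group $\mathbb F_p^\times$, so the cyclic group $C_p$ acts trivially on the target. Restricting to the diagonal, we obtain a class in $H^{pd,pw}(Y\times BC_p)$, where $BC_p$ is the constant sheaf. Its realization is Steenrod's total power of $x$. The cohomology of $BC_p$ has weight zero, so all coefficients of this class lie in $W_{pw}$. Up to units, these include all nonzero $P^ix$. ∎

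We recall some classical facts about the Steenrod algebra $A$; see [Mln58] and [Sch94, Chapter 1]. Its dual has a basis of monomials $\mu$ in $\xi_1,\xi_2,\dots$ and $\tau_0,\tau_1,\dots$, square-free in the $\tau_a$. For $p=2$ we put $\xi_a=\zeta_a^2$ and $\tau_a=\zeta_{a+1}$, where the $\zeta_a$ are Milnor's generators. With $\xi_0=1$, the coaction on $H^*(B)$ is
$$v\mapsto\xi(v)=\sum_{a\ge0}v^{p^a}\xi_a,\qquad u\mapsto u+\tau(v),\qquad\tau(v)=\sum_{a\ge0}v^{p^a}\tau_a.$$

Let $\theta_\mu\in A$ be the dual basis. Let $\ell(\mu)$ be the number of factors $\tau_a$ of $\mu$ plus twice the number of factors $\xi_a$. The module $F=A\iota\subset H^*(K)$ has the basis $\theta_\mu\iota$ with $\ell(\mu)\le m$, and the remaining $\theta_\mu\iota$ vanish. The Hopf algebra $H^*(K)$ is the restricted enveloping algebra $U(F)$.

List the factors of $\mu$ by decreasing index $a_1\ge a_2\ge\cdots$, padding with copies of $\xi_0$, and define
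$$w_n(\mu)=p^{a_1}+\dots+p^{a_n}.$$
We detect classes on the space
$$Z=\coprod_{c=0}^nB^n\times K(0,m-2n+c).$$
Let $f\colon Z\to K$ be given on the $c$-th summand by $u_1\cdots u_cv_{c+1}\cdots v_n$ times the fundamental class of the last factor.

**Proposition 3.3.** *For every $\mu$ we have $\theta_\mu\iota\in W_{w_n(\mu)}$. The resulting classes of weight $w_n(\mu)$, for $\ell(\mu)\le m$, form a basis of $\mathrm{gr}\,F$. The map $f^*\colon\mathrm{gr}\,F\to\bar H(Z)$ is injective.*

*Proof.* Suppose that $\ell(\mu)\le m$. Write $\mu=\pm\mu'\mu''$, where $\mu'$ consists of the first $n$ factors. Let $c$ be the number of $\tau$'s among these. Then $\ell(\mu'')\le m-2n+c$, so some homology class of $K(\mathbb F_p,m-2n+c)$ stabilizes to $\mu''$.

Multiply this class by the class dual to $\prod_jv_j^{p^{a_j}}$, reordering the $a_j$ so that the $\tau$'s come first. By the coaction formula, we obtain $z_\mu\in H_*(Z)$ with
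$$\langle f^*\theta\iota,z_\mu\rangle=\pm\langle\theta,\mu\rangle\ \text{ for all }\theta\in A,\qquad\langle W_w,z_\mu\rangle=0\ \text{ for }w<w_n(\mu).\tag{3.2}$$

Now consider an admissible monomial $P^I=\beta^{\epsilon_0}P^{i_1}\beta^{\epsilon_1}\cdots P^{i_s}\beta^{\epsilon_s}$. Milnor's degree-preserving bijection attaches to it the monomial $\mu_I$ in which $\tau_j$ has exponent $\epsilon_j$ and $\xi_j$ has exponent $i_j-pi_{j+1}-\epsilon_j$. In terms of the indices $a_l$ of $\mu_I$, we have
$$i_j=\sum_{l\,:\,a_l\ge j}p^{a_l-j}.$$
Put $\omega_j=\sum_{l\le n}p^{\max(a_l-j+1,\,0)}$, so that $\omega_{s+1}=n$ and $\omega_1=w_n(\mu_I)$. There are two cases.

- If at most $n$ indices are $\ge j$, then $i_j\le\omega_{j+1}$ and $\omega_j=\omega_{j+1}+(p-1)i_j$.
- Otherwise $i_j\ge\omega_{j+1}$ and $\omega_j=p\,\omega_{j+1}$.

Lemma 3.2 therefore gives $P^I\iota\in W_{w_n(\mu_I)}$, for every $m\ge2n$.

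Taking $m$ large in (3.2), we find that the span of the $P^I$ with $w_n(\mu_I)\le w$ is contained in the span of the $\theta_\mu$ with $w_n(\mu)\le w$. The two spans have the same dimension in each degree, so they agree. This proves the first claim.

By (3.2), the $z_\mu$ induce functionals on $\bar H(Z)$ that are dual, up to sign, to the classes of the $f^*\theta_\mu\iota$. So these classes are linearly independent, and the other two claims follow. ∎

### 3.2. Detection

Let $U_r\subset\bar H(K)$ be the span of the products of at most $r$ elements of $\mathrm{gr}\,F$. It is stable under the reduced powers. Let $f_r\colon(Z_+)^r\to K$ be the sum of $r$ copies of $f$, where the added base point maps to zero.

**Corollary 3.4.** *We have $\bar H(K)=\bigcup_rU_r$, and $f_r^*$ is injective on $U_r$. In particular, $\bar H(K)$ is unstable.*

*Proof.* The subspace $\mathrm{gr}\,F$ of the connected Hopf algebra $\bar H(K)$ consists of primitives and is closed under $p$-th powers. The resulting map $U(\mathrm{gr}\,F)\to\bar H(K)$ is injective on primitives, hence injective [MM65]. By the Poincaré–Birkhoff–Witt theorem, its source has the same dimension as $U(F)=H^*(K)$ in each degree. So it is an isomorphism.

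Let $x\in U_j\setminus U_{j-1}$ with $1\le j\le r$. The $j$-fold reduced coproduct of $x$ is a nonzero element of $(\mathrm{gr}\,F)^{\otimes j}$. Its image in $\bar H(Z)^{\otimes j}$ is nonzero by Proposition 3.3. This image is an alternating sum of pullbacks of $f_r^*x$, so $f_r^*x\ne0$. Finally, $\bar H((Z_+)^r)$ is unstable, because $\bar H(B)$ is. ∎

### 3.3. Mapping spaces

*Proof of Theorem 3.1.* We first prove injectivity. The space $Z'=(Z_+)^r$ is a finite disjoint union of spaces $B^j\times S$, with $S$ constant. For $a\in\mathbb F_p^j$, consider the map
$$B\times B^j\times S\to B^j\times S,\qquad(x,y,s)\mapsto(y+ax,s).$$
By (T1)–(T3), these maps induce an isomorphism $T\bar H(B^j\times S)\simeq\prod_a\bar H(B^j\times S)$. Hence there are finitely many maps $g\colon B\times Z'\to Z'$ such that the $\lambda_g$ are jointly injective.

By Corollary 3.4 and exactness of $T$, the maps $\lambda_{f_rg}$ are jointly injective on $TU_r$. Each of them factors through $\lambda_{\mathrm{ev}}$, since $f_rg$ is adjoint to a map $Z'\to K^B$. So $\lambda_{\mathrm{ev}}$ is injective on $TU_r$ for all $r$, and hence on their union $T\bar H(K)$.

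We now prove surjectivity. Apply Proposition 3.3 and Corollary 3.4 to the factors of (3.1); for the factors of weight zero, use the classical description. We find that the algebra $\bar H(K^B)$ is generated by the classes of $\theta_\mu\iota_i$ and $\theta_\mu\iota'_i$ in weight $w_{n-i}(\mu)$. It suffices to exhibit these as coefficients of powers of $v$. For $i=0$, take the coefficient of $v^0$ in $\mathrm{ev}^*\theta_\mu\iota$.

For $\theta\in A$, the coefficient of $v^j$ in $\mathrm{ev}^*\theta\iota$ is $\sum_h\theta^{(h)}\iota_h+\sum_h\theta'^{(h)}\iota'_h$, where
$$\langle\theta^{(h)},\nu\rangle=\pm\langle\theta,\ \nu\cdot[v^j]\,\xi(v)^h\rangle,\qquad\langle\theta'^{(h)},\nu\rangle=\pm\langle\theta,\ \nu\cdot[v^j]\,\tau(v)\xi(v)^{h-1}\rangle .$$
Here $[v^j]$ extracts the coefficient of $v^j$.

Let $i\ge1$, let $b$ bound the indices in $\mu$, and choose $N$ with $p^{N-1}>np^b$. Let $\rho$ be either $\xi_N^i$ or $\tau_N\xi_N^{i-1}$. We take $\theta=\theta_{\mu\rho}$ and $j=ip^N$.

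A term of $\xi(v)^h$ or $\tau(v)\xi(v)^{h-1}$ is a product of $h\le n$ generators. Its exponent of $v$ is the sum of $p^a$ over their indices $a$. To contribute, the product must divide $\mu\rho$. Then every index is either $N$ or at most $b$, except that for $p=2$ the $\tau$-factor may have index $N-1$.

The indices different from $N$ contribute less than $p^N$ in total. Since the exponent is $ip^N$, there are no such indices, and $h=i$. The only contributing term is therefore $\rho$ itself, and the coefficient of $v^j$ is $\pm\theta_\mu\iota_i$, respectively $\pm\theta_\mu\iota'_i$.

Finally, $w_n(\mu\rho)=j+w_{n-i}(\mu)$. So the same formula holds on associated graded objects, as needed. ∎

## 4. Bousfield–Kan completion

The field $k$ is again arbitrary of characteristic zero. The space $(\mathrm{CB}^sY)^B$ is an infinite product with infinitely many factors of each small degree, so we have to work with its continuous cohomology. We do this by regarding the Eilenberg–Mac Lane spaces as an algebraic theory.

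### 4.1. Setup

Let $\mathcal E_B\subset\mathcal S\mathrm{pc}(B)$ be the full subcategory on the objects $\pi^*K$ with $K\in\mathcal E_k$. For $S\in\{k,B\}$, let $\mathrm{Alg}_S$ be the category of functors from $\mathcal E_S$ to $\infty$-groupoids that preserve finite products. Limits and sifted colimits in $\mathrm{Alg}_S$ are computed pointwise. The functor
$$\mathcal O\colon\mathcal S\mathrm{pc}(S)\to\mathrm{Alg}_S^{\mathrm{op}},\qquad\mathcal O(Y)=\mathrm{Map}(Y,-),$$
preserves colimits and so has a right adjoint $\mathrm{Spec}$. By the Yoneda lemma, $K\simeq\mathrm{Spec}\,\mathcal O(K)$ for $K\in\mathcal E_S$.

**Lemma 4.1.** *Let $Y\in\mathcal S\mathrm{pc}(S)$ be admissible.*

1. *Each $\mathrm{CB}^sY$ is admissible, and $\mathcal O(\mathrm{CB}^sY)$ is a filtered colimit of objects $\mathcal O(K)$ with $K\in\mathcal E_S$.*
2. *We have $|\mathcal O(\mathrm{CB}^\bullet Y)|\simeq\mathcal O(Y)$ and $\hat Y\simeq\mathrm{Spec}\,\mathcal O(Y)$.*
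3. *The complex $\bar H(\mathrm{CB}^\bullet Y)\to\bar H(Y)\to0$ is exact and consists of unstable modules.*

*Proof.* Statement (1) follows by induction from Example 2.2(3), with the colimit taken over the finite subproducts. Since $\mathrm{Spec}$ turns this colimit into a limit, we get $\mathrm{CB}^sY\simeq\mathrm{Spec}\,\mathcal O(\mathrm{CB}^sY)$.

The augmented cosimplicial motive $M(Y)\to M(\mathrm{CB}^\bullet Y)$ is split [BEM, Proposition A.4]. This gives the first half of (2), and applying $\mathrm{Spec}$ gives the second half. It also gives the exactness in (3). The modules $\bar H(\mathrm{CB}^sY)$ are unstable by (1) and Theorem 3.1, and $\bar H(Y)$ is a quotient of the first of them. ∎

If $Y$ is pointed, the same proof applies to the resolution by reduced motives that is used in [BEM]. So the two resolutions have the same totalization.

**Lemma 4.2.** *Completion preserves finite coproducts of admissible spaces over $k$.*

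*Proof.* Let $K_1^\bullet$ and $K_2^\bullet$ be the resolutions of $Y_1$ and $Y_2$. Then $\mathcal O(K_1^\bullet\amalg K_2^\bullet)=\mathcal O(K_1^\bullet)\times\mathcal O(K_2^\bullet)$ has realization $\mathcal O(Y_1\amalg Y_2)$. Each $K_1^s\amalg K_2^s$ is a retract of $K_1^s\times K_2^s\times K(0,0)$, and so is fixed by $\mathrm{Spec}\,\mathcal O$. Hence $\widehat{Y_1\amalg Y_2}\simeq\mathrm{Tot}(K_1^\bullet\amalg K_2^\bullet)\simeq\hat Y_1\amalg\hat Y_2$. ∎

### 4.2. The comparison theorem

By (3.1), $\Gamma$ restricts to a product-preserving functor $\mathcal E_B\to\mathcal E_k$. Precomposition with it has a left adjoint $\mathbf T\colon\mathrm{Alg}_B\to\mathrm{Alg}_k$, which satisfies $\mathbf T\mathcal O(K)=\mathcal O(\Gamma K)$ for $K\in\mathcal E_B$. Since $\mathcal O(Z)\circ\Gamma=\mathcal O(\pi^*Z)$, we have
$$\Gamma\circ\mathrm{Spec}\simeq\mathrm{Spec}\circ\mathbf T.$$
For the same reason, a map $e\colon\pi^*Z\to Y$ induces $\mathbf T\mathcal O(Y)\to\mathcal O(Z)$. If $Y$ and $Z$ are admissible, applying $\mathrm{Spec}$ gives a map $\hat Z\to\Gamma\hat Y$.

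**Theorem 4.3** (Comparison theorem). *Let $Y\in\mathcal S\mathrm{pc}(B)$ and $Z\in\mathcal S\mathrm{pc}(k)$ be admissible, and let $e\colon\pi^*Z\to Y$ be a map such that $\lambda'_e$ is an isomorphism. Then $\hat Z\to\Gamma\hat Y$ is an equivalence.*

*In particular, let $X\in\mathcal S\mathrm{pc}(k)$ be admissible, and let $e\colon B\times Z\to X$ be a map such that $\lambda_e$ is an isomorphism. Then $\hat Z\simeq(\hat X)^B$.*

*Proof.* We show that $\mathbf T\mathcal O(Y)\to\mathcal O(Z)$ is an equivalence. Put $F_\bullet=\mathbf T\mathcal O(\mathrm{CB}^\bullet Y)$. By Lemma 4.1(2), we must show that $|F_\bullet|\simeq\mathcal O(Z)$.

The filtered colimits of objects $\mathcal O(K)$ with $K\in\mathcal E_S$ form the full subcategory $\mathrm{Ind}(\mathcal E_S^{\mathrm{op}})$ of $\mathrm{Alg}_S$. We extend $H^{*,*}$ and $\bar H$ to it by filtered colimits. On $\mathcal O(\mathrm{CB}^sY)$ this recovers the actual cohomology, by Example 2.2(3). Each $F_s$ also lies in such a subcategory. We thus obtain a simplicial flat $\mathbb M$-module $C_\bullet=H^{*,*}(F_\bullet)$, augmented over $H^{*,*}(Z)$.

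For $K\in\mathcal E_B$, the counit $\pi^*\Gamma K\to K$ induces a natural map
$$\lambda'\colon T_1\bar H(K)\to\bar H(B)\otimes\bar H(\Gamma K).$$
It is an isomorphism by Theorem 3.1 and Lemma 2.4. Passing to filtered colimits, and using the hypothesis on $\lambda'_e$, we obtain an isomorphism of augmented complexes
$$\bigl(T_1\bar H(\mathrm{CB}^\bullet Y)\to T_1\bar H(Y)\bigr)\ \simeq\ \bar H(B)\otimes\bigl(C_\bullet/\mathbb M^+C_\bullet\to\bar H(Z)\bigr).$$
The left-hand side is exact, by Lemma 4.1(3) and exactness of $T_1$. Hence $C_\bullet\to H^{*,*}(Z)\to0$ is exact, by Lemma 2.3.

For $d\ge2w$, the simplicial infinite loop space $F_\bullet(K(w,d))$ has homotopy groups $\pi_j=C_\bullet^{d-j,w}$. The spectral sequence of its realization therefore collapses, and the realization is $\mathrm{Map}(Z,K(w,d))$. This proves the first claim.

The second claim follows from Lemma 2.4, because $\pi^*$ commutes with completion. ∎

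## 5. Applications

### 5.1. Fixed points

If $X$ is a smooth $\mu_p$-variety, its completion in $\mathcal S\mathrm{pc}(B)$ restricts over the base point of $B$ to the completion of the underlying space. This is the action of $\mu_p$ on $\hat X$ that we use.

**Theorem 5.1.** *Let $X$ be a smooth quasi-projective $\mu_p$-variety. Suppose that $X\in\mathcal S\mathrm{pc}(B)$ and $X^{\mu_p}\in\mathcal S\mathrm{pc}(k)$ are admissible. Then $\widehat{X^{\mu_p}}\to(\hat X)^{h\mu_p}$ is an equivalence.*

*Proof.* Put $Z=X^{\mu_p}$, and write $X_h=\pi_\sharp X$ for the Borel construction. The class $v$ is a first Chern class, so it is nilpotent on the smooth variety $(X\setminus Z)/\mu_p$. The normal bundle of $Z$ contains only nontrivial characters, so its equivariant Euler class is invertible once $v$ is. By the Gysin sequence, the restriction $H^{*,*}(X_h)\to H^{*,*}(B\times Z)$ becomes an isomorphism after inverting $v$.

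The same then holds for $\bar H(X_h)\to\bar H(B\times Z)$. This is a map of finitely generated free $\mathbb F_p[v]$-modules, so it is injective with finite cokernel. Hence $T_1$ turns it into an isomorphism.

The module $\bar H(Z)$ is finite, so $T_1\bar H(B\times Z)\simeq\bar H(B)\otimes\bar H(Z)$ by (T2). The composite of these two isomorphisms is $\lambda'_e$ for the inclusion $e$ of $Z$, and Theorem 4.3 applies. ∎

**Example 5.2.** Let $X$ be as in Theorem 2. The Białynicki-Birula decomposition is $\mu_p$-equivariant, so the motive of $X$ over $B$ is an iterated extension of motives $\mathbb F_p(w)[2w]$. The extensions split because $H^{2j+1,j}(B)=0$ for all $j$. The variety $X^{\mu_p}$ again satisfies the hypothesis of Theorem 2, so it is admissible as well. This proves Theorem 2.

### 5.2. Classifying spaces

**Theorem 5.3.** *The multiplication maps $\mu_p\times Z(\rho)\to\mathrm{GL}_n$ induce an equivalence $\coprod_\rho\widehat{BZ(\rho)}\simeq(\widehat{B\mathrm{GL}_n})^B$.*

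*Proof.* Each $Z(\rho)$ is a product of general linear groups, so all the classifying spaces are admissible. We have $\bar H(B\mathrm{GL}_n)=R^{\Sigma_n}$, where $R=\mathbb F_p[t_1,\dots,t_n]$. By (T1) and (T3),
$$T(R^{\Sigma_n})\simeq\Bigl(\prod_{a\in\mathbb F_p^n}R\Bigr)^{\Sigma_n}\simeq\prod_{a\in\mathbb F_p^n/\Sigma_n}R^{\mathrm{Stab}(a)}\simeq\prod_\rho\bar H(BZ(\rho)).$$
Restricting to the diagonal torus shows that this isomorphism is $\lambda_e$. We conclude by Theorem 4.3 and Lemma 4.2. ∎

### 5.3. $S^1$-spectra

From now on we assume that $\mathrm{cd}_2(k)<\infty$. Null objects are closed under limits and retracts, and $\Omega^\infty_{S^1}$ preserves them. For a finite group $G$, we write $(-)_{hG}$ for the colimit over the groupoid $BG$.

**Lemma 5.4.** *Constant $S^1$-spectra are null, and so are $S^1$-spectra on which $p$ is invertible.*

*Proof.* A constant sheaf of spectra has the same value on all connected smooth schemes, in particular on each $B_s$. This gives the first claim.

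The base point $*\to B$ is the realization of a simplicial map given in degree $s$ by $[p]\times\mathrm{id}$ on $\mathbb G_m\times\mathbb G_m^s$, where $[p](x)=x^p$. By Morel's theorem [Mor12], the ring of endomorphisms of $\Sigma^\infty_{S^1}\mathbb G_m$ is $\mathrm{GW}(k)$, and $[p]$ has rank $p$. Since $k$ is not formally real, the kernel of the rank is a nil ideal. So $[p]$ becomes invertible once $p$ is. Hence $\Sigma^\infty_{S^1}B[1/p]=0$, which gives the second claim. ∎

**Lemma 5.5.** *Let $V$ be a permutation representation of a finite group $G$. Then $E=\Sigma^\infty_{S^1}\mathrm{Th}(V)_{hG}$ is null.*

*Proof.* Let $w=\dim V$. If $w=0$, then $E$ is constant. So let $w\ge1$, and put $Y=\Sigma^j\mathrm{Th}(V)_{hG}$ for some $j\ge1$.

By the Thom isomorphism, the reduced motive of $Y$ is $\mathbb F_p(w)[2w]\otimes C$, where $C=C_*(BG)[j]$. By Lemma A.1, $\Sigma^\infty_{S^1}QY$ is the sum of the spectra $\Sigma^\infty_{S^1}(Y^{\wedge r})_{h\Sigma_r}$. The $r$-th of these has motive $\mathbb F_p(rw)[2rw]\otimes(C^{\otimes r})_{h\Sigma_r}$.

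Thus $QY$ is admissible, and $\bar H(QY)$ is a sum of modules each concentrated in a single weight. By (T2) and Theorem 4.3, applied to the projection $B\times QY\to QY$, the space $\widehat{QY}$ is null.

The space $QY$ is simply connected and $1$-effective. For such spaces, [BEM, Remark 6.33 and Theorem 6.51] identify the connected cover of the Bousfield–Kan completion with the unstable $p$-completion. The latter is $\tau_{\ge1}\Omega^\infty_{S^1}\Sigma^jE^\wedge_p$ [BEM, Appendix C].

Taking loops, we find that $\Omega^\infty_{S^1}\Sigma^{j-1}E^\wedge_p$ is null for all $j\ge1$. Hence $E^\wedge_p$ is null. The fiber of $E\to E^\wedge_p$ is null by Lemma 5.4, and so $E$ is null. ∎

**Theorem 5.6.** *Let $E$ be a finite cellular $S^1$-spectrum and $G\subset\Sigma_r$ a subgroup. Then $(E^{\wedge r})_{hG}$ is null. In particular, $E$ is null.*

*Proof.* Passing to retracts, we may assume that $E$ has a finite filtration with layers $\Sigma^cS^{2n,n}$, where $c\in\mathbb Z$ and $n\ge0$. This induces a finite $G$-equivariant filtration of $E^{\wedge r}$. Its layers are finite sums of spectra induced from spectra $S^\xi\wedge\mathrm{Th}(V)$ with an action of a subgroup $G'\subset G$. Here $V$ is a permutation representation of $G'$, and $S^\xi$ is the topological sphere of a virtual real representation.

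The spectrum $S^\xi$ lies in the thick subcategory generated by the orbits $(G'/G'')_+$. Therefore $(E^{\wedge r})_{hG}$ lies in the thick subcategory generated by the spectra $\Sigma^\infty_{S^1}\mathrm{Th}(V)_{hG''}$. These are null by Lemma 5.5. ∎

### 5.4. Motivic spaces

**Theorem 5.7** (Sullivan conjecture). *Every nilpotent finite cellular motivic space $X$ is null.*

*Proof.* By Proposition A.2, $X\simeq\mathrm{Tot}\,Q^{\bullet+1}X$. It thus suffices to show that $\Sigma^\infty_{S^1}Q^sX$ is null for all $s\ge0$.

Put $E=\Sigma^\infty_{S^1}X$. By Lemma A.1 and induction on $s$, the spectrum $\Sigma^\infty_{S^1}Q^sX$ is a sum of spectra $(E^{\wedge r})_{hG}$ with $G\subset\Sigma_r$, finitely many for each $r$. Such a summand is $r$-connective, because $X$ is connected. Smooth schemes of finite type have finite Nisnevich cohomological dimension, so the sum is also a product. Each factor is null by Theorem 5.6. ∎

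**Corollary 5.8.** *Let $X$ be a pointed smooth variety. Every pointed map $B\to X$ in $\mathcal S\mathrm{pc}(k)$ becomes zero in $\mathcal{SH}(k)$.*

*Proof.* Let $\sigma^\infty\dashv\omega^\infty$ be the adjunction between $S^1$-spectra and $\mathcal{SH}(k)$, and put $E=\Sigma^\infty_{S^1}X$. It is enough to factor the unit $E\to\omega^\infty\sigma^\infty E$ through a null spectrum.

The spectrum $\sigma^\infty E$ is dualizable [Rio05]. Its dual is compact, hence a retract of $\Sigma^{-2a,-a}\sigma^\infty D$ for some compact $S^1$-spectrum $D$ and some $a\ge0$. So $\omega^\infty\sigma^\infty E$ is a retract of
$$\underline{\mathrm{Map}}(D,\omega^\infty\sigma^\infty S^{2a,a})\simeq\operatorname*{colim}_b\ \underline{\mathrm{Map}}\bigl(D\wedge S^{2b,b},\,S^{2a+2b,a+b}\bigr).$$
Since $E$ is compact, the unit factors through one term of this colimit. That term is null, because its target is null by Theorem 5.6. ∎

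## Appendix A. The resolution by $S^1$-stabilization

**Lemma A.1** (Snaith splitting). *For a pointed connected motivic space $Y$, we have*
$$\Sigma^\infty_{S^1}QY\simeq\bigoplus_{r\ge1}\Sigma^\infty_{S^1}(Y^{\wedge r})_{h\Sigma_r}.$$
*If $Y$ is $1$-effective, then so is $QY$.*

*Proof.* Let $CY$ be the free $\mathcal E_\infty$-monoid on the pointed presheaf $Y$. It has a filtration with layers $(Y^{\wedge r})_{h\Sigma_r}$, and this filtration splits stably, naturally in $Y$ [CMT78]. Both claims follow once we identify $QY$ with the motivic localization of $CY$.

This localization is a connected $\mathcal E_\infty$-monoid, hence the infinite loop space of a connected sheaf of spectra $E$. The homotopy sheaves of $E$ are those of a connected motivic space, so they are strictly $\mathbb A^1$-invariant [Mor12]. Thus $E$ is $\mathbb A^1$-local, and it has the universal property of $\Sigma^\infty_{S^1}Y$. ∎

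By a *nilpotent* motivic space we mean a pointed space $X$ with a tower $X\to X_\bullet$ such that:

- $X_0=*$, and the connectivity of $X\to X_i$ tends to infinity;
- there are fiber sequences $X_{i+1}\to X_i\to K(A_i,n_i)$ with $X_{i+1}$ connected, $A_i$ strictly $\mathbb A^1$-invariant and $n_i\ge2$.

Simply connected motivic spaces and their loop spaces are nilpotent.

**Proposition A.2.** *If $X$ is nilpotent, then $X\simeq\mathrm{Tot}\,Q^{\bullet+1}X$.*

*Proof.* We apply [BEM, §§3 and 5] to the adjunction between Nisnevich sheaves and motivic $S^1$-spectra, taking the connective spectra as the solid connective objects. The axioms hold for the following reasons.

- Axioms (C) and (S3) say that $\Omega^\infty_{S^1}$ preserves sifted colimits of connective spectra and is conservative on them. This is shown in [BEM, Lemmas 6.5 and 6.29].
- Axioms (M) and (S1) follow from Morel's stable connectivity theorem [Mor12].
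- Axiom (S2) says that $\Sigma^\infty_{S^1}\Omega^\infty_{S^1}E\to E$ is an isomorphism on $\pi_1$ for connected $E$. Before motivic localization this map has $2$-connective fiber, and localization preserves that.

Let $P(Y)$ be the protruncation of the tower of partial totalizations of $Q^{\bullet+1}Y$. By the principal fibration lemma [BEM, Theorem 5.7], $P$ preserves the fiber sequences $X_{i+1}\to X_i\to K(A_i,n_i)$. The resolution of $K(A_i,n_i)$ is split, since this space is in the image of $\Omega^\infty_{S^1}$. By induction, $P(X_i)$ is the protruncation of $X_i$.

By [BEM, Proposition 5.3], the connectivity of the map from the tower of $X$ to that of $X_i$ tends to infinity with $i$, uniformly in the stage. Hence $P(X)$ is the protruncation of $X$. The Nisnevich topos is Postnikov complete, so taking limits proves the claim. ∎
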